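# Low-degree hardness implies sum-of-squares lower bounds

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the pseudo-calibrated moment matrix of a planted problem is positive semidefinite, up to exponentially small error, whenever a weighted low-degree norm is bounded. No symmetry is assumed. This proves the conjecture of Hopkins, Kothari, Potechin, Raghavendra, Schramm and Steurer for finite alphabets, independent resampling and robustly satisfied constraints. It also gives linear-degree sum-of-squares lower bounds for independent set and coloring in sparse random graphs, and the optimal tradeoff, up to logarithms, for random tensors.

## 1. Introduction

Meka, Potechin and Wigderson [MPW] proved sum-of-squares (SoS) lower bounds for planted clique in three steps. They wrote down a moment matrix whose entries are low-degree polynomials of the input, showed that its expectation is positive semidefinite (PSD), and controlled the rest by traces of powers. Barak et al. [BHK+] turned the first step into a general recipe, *pseudo-calibration*. Proving positivity has remained a separate task for each problem.

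Hopkins et al. [HKP+, Conjecture 1.2] conjectured a general principle. If SoS refutes random instances of a problem whose planted solutions survive heavy noise, then a scalar low-degree polynomial distinguishes planted instances from random ones. They proved this with the scalar polynomial replaced by the top eigenvalue of a matrix polynomial.

Potechin and Rajendran [PR] later gave sufficient conditions for positivity, to be checked problem by problem. Low-degree bounds are known to limit some other classes of tests [KWB, BBH+, HKK+], while the analogous conjecture for all efficient algorithms is false [BHJK, A1]. To my knowledge, no general implication for SoS was known.

### Notation

Let $\nu$ be a distribution on a set $\Omega$ of size $q$, with least mass $\alpha>0$. The null instance is $G\sim\nu^N$, and $\|\cdot\|_2$ refers to this law. A function of $G$ has *degree* at most $D$ if it is a sum of functions of at most $D$ coordinates each. For a distribution $\mathbb P$ on $\Omega^N$, put
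$$\mathrm{Adv}_D(\mathbb P)=\max\{\mathbb E_{\mathbb P}\,\pi:\ \deg\pi\le D,\ \|\pi\|_2=1\}.$$
Restricting to $\pi$ with null mean zero gives the value $(\mathrm{Adv}_D^2-1)^{1/2}$.

A *partial instance* is an element $z$ of $(\Omega\cup\{*\})^N$. A random *completion* of $z$ fills its stars independently from $\nu$.

A degree-$2r$ *refutation* of axioms $g_j(x)=0$, $f_j(x)\ge0$ is an identity
$$-1=s_0+\sum_j s_jf_j+\sum_j h_jg_j,$$
where the $s_j$ are sums of squares and all terms have degree at most $2r$. Its *weight* is the sum of the squared $\ell_2$ coefficient norms of the polynomials being squared, plus the $\ell_1$ coefficient norms of the $h_j$.

### Results

**Theorem A.** Fix $\Omega,\nu$ and $c,K>0$. There is a constant $C$ such that the following holds for every fixed $r\ge1$ and all large $n$.

Let $N\le n^K$. Take at most $n^K$ axioms $g_j(x,G)=0$, $f_j(x,G)\ge0$ of degree at most $K$ in $x$. Their coefficients are functions of $G$ of degree at most $K$, bounded by 1.

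Let $\mathbb P$ be any distribution. Draw $G^*\sim\mathbb P$, and form $z$ by keeping each coordinate independently with probability $n^{-c}$. Let $x\in[-1,1]^n$ depend arbitrarily on $(G^*,z)$. Assume:

1. With probability at least $1/2$, the pair $(z,x)$ is *robustly feasible*. This means that, over a random completion of $z$, each $g_j$ vanishes, and each $f_j$ has mean at least $n^{-K}$ and standard deviation at most $n^{-c}$ times its mean.
2. With probability at least $1/2$ over the null instance, the axioms have a degree-$2r$ refutation of weight at most $n^{Kr}$.

Then $\mathrm{Adv}_{Cr}(\mathbb P)\ge n^{c/2}$.

The conjecture asks for a distinguisher of degree $O(r\log n)$; we obtain degree $O(r)$. Corollary 2 gives positivity for growing degrees and much less noise.

The next three theorems are unconditional. The degree-$2r$ *SoS value* of a maximization problem is the largest objective value of a linear functional $\Lambda$ on polynomials of degree at most $2r$ that has $\Lambda[1]=1$, is nonnegative on squares, and vanishes on multiples of the equations.

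**Theorem B (independent set).** There is an absolute $c>0$ such that, for $d\ge2$ and $1\le r\le cn/(d\log d)$, the degree-$2r$ SoS value of maximum independent set in $G(n,d/n)$ is at least $cn/\sqrt d$ with high probability.

The previous bounds were $n/(\sqrt d\,(r\log n)^{O(1)})$ for $d\ge\log^2n$ [JPR+], and $\Omega(n/(\sqrt d\,r^4))$ for fixed $r$ and large constant $d$ [KPX]. Both become trivial once $r$ exceeds a small power of $d$. Theorem B is optimal in value up to a constant, since degree two already gives $O(n/\sqrt d)$ [CO]. It is optimal in degree up to $O(\log^2d)$, since degree $O(n\log d/d)$ is exact.

**Theorem C (coloring).** There is an absolute $C$ such that, for fixed $d\ge2$ and $k\ge C\sqrt d\log d$, there is $\delta>0$ with the following property. With high probability, $k$-colorability of $G(n,d/n)$ has no refutation of degree at most $\delta n$ and weight at most $\mathrm e^{\delta n}$.

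The chromatic number is about $d/(2\log d)$, and degree two refutes colorability for $k\le c\sqrt d$. Earlier SoS lower bounds treated degree two on sparse graphs [CO, BKM] and higher degree on $G(n,1/2)$ [KM, PX].

**Theorem D (random tensors).** Fix $k\ge3$, and let $G_e$ be independent random signs indexed by the $k$-subsets of $[n]$. For $k/2\le r\le n$, the degree-$2r$ SoS value of $\sum_eG_e\prod_{i\in e}x_i$ over $\{\pm1\}^n$ is, with high probability, at least
$$\frac{c_k\,n^{3k/4}}{(r\log(\mathrm en/r))^{k/4-1/2}\,\log n}.$$

This matches the algorithms of [RRS, BGL] up to logarithmic factors. In this normalization, the previous lower bound was $n^{3k/4-\epsilon}$ for $r\le n^{c\epsilon}$, with a small constant $c$ [HKP+, PR].

### Scope

The conjecture in [HKP+] is stated informally. Its framework also allows continuous alphabets and correlated resampling, such as resampling by vertices. Theorem A does not cover those variants. It also asks that inequalities hold with a margin, as in condition 1. Theorems A and C restrict the weight of refutations, while Theorems B and D have no such restriction.

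### Method

Like [MPW], we use an explicit low-degree certificate that is positive on average. We use the trace of the power $1+s$, with $0<s\le1$, and apply it to the negative part of the certificate. We take matrix square roots one coordinate at a time, and this trace never increases.

Testing against PSD-valued functions follows [HKP+]. Approximating such functions by low-degree squares goes back to Lee, Raghavendra and Steurer [LRS]. The induction is modeled on proofs of hypercontractivity. The recent preprint [A2] treats the neighboring question of the size of semidefinite programs; I have not compared its proofs with Section 3.

## 2. The positivity theorem

Fix a centering parameter $t\in[0,1]$ and integers $D,r\ge1$. For $a\in\Omega$, define functions of one coordinate by
$$\phi_a(z)=\mathbf 1[z=a]-t\nu(a),\qquad \psi_a(G)=\frac{\mathbf 1[G=a]}{\nu(a)}-1,\qquad \phi_*=\psi_*=1.$$
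For $\sigma\in(\Omega\cup\{*\})^N$, let $\phi_\sigma,\psi_\sigma$ be the corresponding products, and let $|\sigma|$ count the non-stars. The $\phi_\sigma$ form a basis for the functions of partial instances.

Since $\sum_a\nu(a)\psi_a=0$, a random completion of $z$ has density
$$L_z(G)=\sum_\sigma\phi_\sigma(z)\psi_\sigma(G)$$
with respect to $\nu^N$. The terms with $|\sigma|\le 2D$ form its orthogonal projection $L_z^{\le2D}$ onto degree at most $2D$. We also have
$$\Big\|\sum_\sigma c_\sigma\psi_\sigma\Big\|_2^2\le\sum_\sigma\alpha^{-|\sigma|}c_\sigma^2. \tag{1}$$
This is immediate for one coordinate, and tensor products of Hilbert space contractions are contractions.

A *planted model* is any random pair $(z,x)$ with $x\in[-1,1]^n$. Write $G'$ for a random completion of $z$. The pseudo-calibrated functional is
$$\tilde{\mathbb E}_G[f]=\mathbb E_{z,x}\big[f(x)L_z^{\le2D}(G)\big].$$
Let $u(x)$ be the vector of monomials of degree at most $r$. Put $X(G)=\tilde{\mathbb E}_G[uu^\top]$, and let $X_-\succeq0$ be its negative part.

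Let $v$ range over the $m=\binom{n+2r}{2r}$ monomials of degree at most $2r$. For $\rho>0$, put
$$B_v=\sum_{|\sigma|\le2D}\rho^{-2|\sigma|}\big(\mathbb E[v(x)\phi_\sigma(z)]\big)^2,\qquad B=\sum_vB_v.$$
Finally, let $\Gamma=\max\{\mathbb E\,\pi(G')^2:\deg\pi\le2D,\ \|\pi\|_2=1\}$.

**Theorem 1.** Let $\ell\ge\log(\mathrm e+qN/D)$; if $t=0$, one may instead take $\ell=1$. Suppose that $\rho\ge t$ and $\varepsilon:=500\rho\ell/\alpha\le1$.

(a) $\ \mathbb E_G\|X_-\|_F^2\le m^2\varepsilon^DB$.

(b) Let $g=\sum_vg_v(G)v(x)$, where $|g_v|\le1$ and $\deg g_v\le D/2$. Then $\mathbb E_G\tilde{\mathbb E}_G[g]=\mathbb E\,g(x,G')$, and
$$\|\tilde{\mathbb E}_G[g]\|_2\le\big(\Gamma\,\mathbb E\,g(x,G')^2\big)^{1/2}+(m\varepsilon^DB)^{1/2}.$$

**Corollary 2.** Let $G^*\sim\mathbb P$ be arbitrary. Let $z$ keep each coordinate independently with probability $t$, where $0<t\le10^{-7}\alpha^2/\log^2(\mathrm e+qN/D)$. Let $x$ depend arbitrarily on $(G^*,z)$. Then
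$$\mathbb E_G\|X_-\|_F^2\le m^3\,2^{-D}\,\mathrm{Adv}_{4D}(\mathbb P).$$

## 3. Approximation by low-degree squares

Let $Q$ be a function on $\Omega^N$ whose values are PSD matrices. Write $\|Q\|_2^2=\mathbb E\|Q\|_F^2$, and let
$$\bar Q(z)=\mathbb E_G[Q(G)L_z(G)]$$
be its average over completions of $z$. For a matrix-valued function $F=\sum_\sigma F_\sigma\phi_\sigma$, put
$$\|F\|_{[w]}^2=\sum_\sigma w^{|\sigma|}\|F_\sigma\|_F^2.$$

**Proposition 3.** Let $t,\ell,\rho,\varepsilon$ be as in Theorem 1, and let $Q$ have size at most $m$. There is a matrix-valued function $F^{\le}=\sum_{|\sigma|\le D}F_\sigma\phi_\sigma$ with
$$\|\bar Q-F^{\le}(F^{\le})^\top\|_{[\rho^2]}\le\sqrt m\,\varepsilon^{D/2}\|Q\|_2.$$

The proof uses three lemmas.

**Lemma 4 (one coordinate).** Let $0<s\le1$, and let $Q_a\succeq0$ for $a\in\Omega$. Put
$$A=\sum_a\nu(a)Q_a,\qquad \Delta_a=Q_a^{1/2}-A^{1/2},\qquad V=\sum_a\nu(a)\Delta_a^2.$$
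Then $\operatorname{tr}(A+\tfrac s4V)^{1+s}\le\sum_a\nu(a)\operatorname{tr}Q_a^{1+s}$.

*Proof.* For $\lambda,\mu\ge0$,
$$\mu^{1+s}\ge\lambda^{1+s}+(1+s)\lambda^s(\mu-\lambda)+s\lambda^s(\sqrt\mu-\sqrt\lambda)^2. \tag{2}$$
This is clear for $\lambda=0$. Otherwise scale to $\lambda=1$ and write $\mu=y^2$. Then (2) is $y$ times Bernoulli's inequality $y^{1+2s}\ge1+(1+2s)(y-1)$.

As in Klein's inequality, apply (2) to an eigenvalue $\lambda$ of $A$ and an eigenvalue $\mu$ of $Q_a$. Multiply by the squared inner product of the eigenvectors, and sum over both eigenbases. This gives
$$\operatorname{tr}Q_a^{1+s}\ge\operatorname{tr}A^{1+s}+(1+s)\operatorname{tr}\big(A^s(Q_a-A)\big)+s\operatorname{tr}(A^s\Delta_a^2).$$
Averaging over $a$, we get
$$\sum_a\nu(a)\operatorname{tr}Q_a^{1+s}\ge\operatorname{tr}A^{1+s}+s\operatorname{tr}(A^sV).$$

Next, $\Delta_a^2\preceq2Q_a+2A$. Hence $V\preceq4A$, and $M:=A+\frac s4V\preceq2A$. Convexity of $M\mapsto\operatorname{tr}M^{1+s}$ and operator monotonicity of $M\mapsto M^s$ give
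$$\operatorname{tr}M^{1+s}-\operatorname{tr}A^{1+s}\le(1+s)\tfrac s4\operatorname{tr}(M^sV)\le\tfrac{(1+s)2^s}{4}\,s\operatorname{tr}(A^sV)\le s\operatorname{tr}(A^sV).\qquad∎$$

**Lemma 5 (all coordinates).** Let $0<s\le1$ and $\gamma=\alpha s/4$. There is a PSD block matrix $P=(P_{\sigma\tau})$ such that $\operatorname{tr}P^{1+s}\le\mathbb E\operatorname{tr}Q^{1+s}$ and, for all $z$,
$$\bar Q(z)=\sum_{\sigma,\tau}\gamma^{-(|\sigma|+|\tau|)/2}\phi_\sigma(z)\phi_\tau(z)P_{\sigma\tau}.$$

*Proof.* Induct on $N$, for matrices of every size. For $N=0$, take $P=Q$.

For the inductive step, fix $G_1,\dots,G_{N-1}$. Use the notation of Lemma 4 with $Q_a=Q(G_1,\dots,G_{N-1},a)$. The average of $Q$ over completions of $z_N$ is $A$ if $z_N=*$, and $Q_a$ if $z_N=a$. Its square root is therefore
$$A^{1/2}+\sum_{a\in\Omega}\mathbf 1[z_N=a]\Delta_a=C_*+\gamma^{-1/2}\sum_{a\in\Omega}\phi_a(z_N)C_a, \tag{3}$$
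where
$$C_a=\sqrt\gamma\,\Delta_a,\qquad C_*=(1-t)A^{1/2}+t\sum_a\nu(a)Q_a^{1/2}.$$
Operator convexity of the square gives $C_*^2\preceq A$.

Form the PSD block matrix $Q'=(C_aC_b)_{a,b\in\Omega\cup\{*\}}$. The $C_a$ are symmetric, so $Q'$ has the same nonzero eigenvalues as
$$C_*^2+\gamma\sum_{a\in\Omega}\Delta_a^2\preceq A+\tfrac s4V.$$
By Lemma 4, $\operatorname{tr}(Q')^{1+s}\le\mathbb E_{G_N}\operatorname{tr}Q^{1+s}$.

Squaring (3) expresses the average of $Q$ over completions of $z_N$ as
$$\sum_{a,b}\gamma^{-(|a|+|b|)/2}\phi_a(z_N)\phi_b(z_N)Q'_{ab}.$$
This is linear in $Q'$, so it commutes with averaging over the other coordinates. Now apply the induction hypothesis to the PSD-valued function $Q'(G_1,\dots,G_{N-1})$. ∎

**Lemma 6 (products).** If $t\le\theta\le1$, then $\|FF'^\top\|_{[\theta^2]}\le\|F\|_{[6\theta]}\|F'\|_{[6\theta]}$.

*Proof.* Induct on $N$. The case $N=0$ is submultiplicativity of the Frobenius norm.

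Expand in the last coordinate as $F=F_*+\sum_a\phi_aF_a$, and likewise for $F'$ and $E=FF'^\top$. With $t_a=t\nu(a)$, we have
$$\phi_a\phi_b=\delta_{ab}(\phi_a+t_a)-t_b\phi_a-t_a\phi_b-t_at_b.$$
Hence
$$E_*=F_*F_*'^\top+\sum_{a,b}(\delta_{ab}t_a-t_at_b)F_aF_b'^\top,$$
$$E_a=F_aF_*'^\top+F_*F_a'^\top+F_aF_a'^\top-\sum_bt_b(F_aF_b'^\top+F_bF_a'^\top).$$
Put $f_0=\|F_*\|_{[6\theta]}$ and $f_1^2=\sum_a\|F_a\|^2_{[6\theta]}$, and define $g_0,g_1$ in the same way from $F'$. By induction and the triangle inequality,
$$\begin{aligned}\|E\|_{[\theta^2]}^2&\le(f_0g_0+2tf_1g_1)^2+\theta^2(f_1g_0+f_0g_1+3f_1g_1)^2\\&\le f_0^2g_0^2+(2t+3\theta^2)(f_1^2g_0^2+f_0^2g_1^2)+(4t^2+27\theta^2)f_1^2g_1^2\\&\le(f_0^2+6\theta f_1^2)(g_0^2+6\theta g_1^2).\qquad∎\end{aligned}$$

*Proof of Proposition 3.* Apply Lemma 5 with $s=1/\ell$, and factor
$$P_{\sigma\tau}=\gamma^{(|\sigma|+|\tau|)/2}F_\sigma F_\tau^\top.$$
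Then $\bar Q=FF^\top$, where $F=\sum_\sigma F_\sigma\phi_\sigma$. Split $F=F^{\le}+F^{>}$ at degree $D$, and put
$$E=\bar Q-F^{\le}(F^{\le})^\top=F^{>}F^\top+F^{\le}(F^{>})^\top.$$

*Case $\ell\ge\log(\mathrm e+qN/D)$.* The number of $\sigma$ with $|\sigma|=j$ is
$$n_j=q^j\tbinom Nj\le\mathrm e^D(qN/D)^j,$$
so $n_j^s\le\mathrm e^{D+j}$. Hölder's inequality for Schatten norms, followed by the power-mean inequality, gives
$$\gamma^j\sum_{|\sigma|=j}\|F_\sigma\|_F^2=\sum_{|\sigma|=j}\operatorname{tr}P_{\sigma\sigma}\le(mn_j)^{\frac s{1+s}}\big(\mathbb E\operatorname{tr}Q^{1+s}\big)^{\frac1{1+s}}\le\sqrt m\,\mathrm e^{D+j}\|Q\|_2.$$
We have $6\rho\mathrm e/\gamma=24\mathrm e\rho\ell/\alpha\le\varepsilon/\mathrm e^2$. So level $j$ contributes at most $\sqrt m\,\|Q\|_2\,\mathrm e^D(\varepsilon/\mathrm e^2)^j$ to $\|F\|^2_{[6\rho]}$. By Lemma 6,
$$\|E\|_{[\rho^2]}\le2\|F\|_{[6\rho]}\|F^{>}\|_{[6\rho]}\le\frac{2\sqrt m\,\|Q\|_2\,\mathrm e^D(\varepsilon/\mathrm e^2)^{(D+1)/2}}{1-\mathrm e^{-2}}\le\sqrt m\,\varepsilon^{D/2}\|Q\|_2.$$

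*Case $t=0$, $\ell=1$.* Now $\phi_\sigma\phi_\tau=\phi_{\sigma\cup\tau}$ if the two partial assignments are consistent, and the product is zero otherwise. Thus $E_\omega=0$ for $|\omega|\le D$.

Every other $E_\omega$ is a sum of at most $3^{|\omega|}$ blocks $P_{\sigma\tau}$, with coefficients at most $\gamma^{-|\omega|}$. Each block occurs for at most one $\omega$. Since $3\rho^2/\gamma^2=48\rho^2/\alpha^2\le\varepsilon$, Cauchy–Schwarz gives
$$\|E\|^2_{[\rho^2]}\le\varepsilon^D\operatorname{tr}P^2\le\varepsilon^D\|Q\|_2^2.\qquad∎$$

## 4. Proof of Theorem 1

**(a)** Put $K_\sigma=\mathbb E[\phi_\sigma(z)uu^\top]$, so that $X=\sum_{|\sigma|\le2D}K_\sigma\psi_\sigma$. A monomial occurs at most once in each row of $uu^\top$. Therefore
$$\sum_{|\sigma|\le 2D}\rho^{-2|\sigma|}\|K_\sigma\|_F^2\le mB.$$

Apply Proposition 3 to $Q=X_-$, and let $S=F^{\le}(F^{\le})^\top$. Since $S$ has degree at most $2D$,
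$$\sum_{|\sigma|\le2D}\langle S_\sigma,K_\sigma\rangle=\mathbb E[u^\top S(z)u]\ge0.$$
The coefficients of $\bar Q$ are $\bar Q_\sigma=\mathbb E_G[Q\psi_\sigma]$. Hence
$$\|Q\|_2^2=-\mathbb E_G\langle Q,X\rangle\le\sum_{|\sigma|\le2D}\langle S_\sigma-\bar Q_\sigma,K_\sigma\rangle\le\sqrt m\,\varepsilon^{D/2}\|Q\|_2\sqrt{mB}.$$
This proves (a).

**(b)** If $\deg\pi\le3D/2$, then $\pi\cdot g(x,\cdot)$ has degree at most $2D$. Truncating $L_z$ does not change the inner product with this function, so
$$\mathbb E_G\big[\pi(G)\,\tilde{\mathbb E}_G[g]\big]=\mathbb E[\pi(G')g(x,G')].$$
Taking $\pi=1$ gives the identity. By Cauchy–Schwarz, the projection of $\tilde{\mathbb E}_G[g]$ onto degree at most $3D/2$ has norm at most $(\Gamma\,\mathbb E\,g(x,G')^2)^{1/2}$.

In the expansion
$$\tilde{\mathbb E}_G[g]=\sum_vg_v(G)\sum_{|\sigma|\le2D}\mathbb E[v\phi_\sigma]\,\psi_\sigma(G),$$
the terms with $|\sigma|\le D$ have degree at most $3D/2$. By (1) and $\rho^2/\alpha\le\varepsilon$, the other terms have total norm at most $\sum_v(\varepsilon^DB_v)^{1/2}\le(m\varepsilon^DB)^{1/2}$. This bounds the orthogonal remainder. ∎

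## 5. Arbitrary planted distributions

We use hypercontractivity in the following form [O, Chapter 10]: for fixed $\Omega,\nu$, fixed degree and fixed $i$, we have $\|\pi\|_i=O(\|\pi\|_2)$.

**Lemma 7.** Let $z$ keep each coordinate of $G^*\sim\mathbb P$ independently with probability $t>0$. For any jointly distributed random variable $v$,
$$\sum_{|\sigma|\le2D}(6t)^{-|\sigma|}\big(\mathbb E[v\phi_\sigma(z)]\big)^2\le\mathbb E[v^2]\cdot\mathrm{Adv}_{4D}(\mathbb P).$$

*Proof.* By duality and Cauchy–Schwarz, it suffices to show that $\mathbb Ef(z)^2\le\mathrm{Adv}_{4D}$ whenever $f$ has degree at most $2D$ and $\|f\|_{[6t]}=1$.

Put $\pi(G^*)=\mathbb E[f(z)^2\mid G^*]$, which has degree at most $4D$. Conditional expectation sends $\phi_a(z_i)$ to $t(\mathbf 1[G_i^*=a]-\nu(a))$. As in (1), this gives $\|\pi\|_2\le\|f^2\|_{[t^2]}$, which is at most 1 by Lemma 6. So $\mathbb E_{\mathbb P}\pi\le\mathrm{Adv}_{4D}$. ∎

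*Proof of Corollary 2.* Take $\rho=\sqrt{6t}$ and $\ell=\log(\mathrm e+qN/D)$. Then $\varepsilon\le1/2$, and $B\le m\,\mathrm{Adv}_{4D}$ by Lemma 7. Apply Theorem 1(a). ∎

*Proof of Theorem A.* Let $k=C_1r$ and $D=C_2k$, with large integers $C_1,C_2$ chosen in that order. Implied constants in exponents depend only on $c$ and $K$. Suppose, for a contradiction, that $\mathrm{Adv}_{4D}<n^{c/2}$.

Condition the planted model on robust feasibility. Take $t=n^{-c}$, $\rho=\sqrt{6t}$ and $\ell=\log(\mathrm e+qN)$, so that $\varepsilon\le n^{-c/3}$. Conditioning costs a factor of at most 2. Thus Lemma 7 gives $B_v\le2n^{c/2}$ for every $v$ bounded by 1.

Resampling preserves degree and contracts $\|\cdot\|_2$. Hence $\mathbb E\,\pi(G')^2\le2\,\mathrm{Adv}_{4D}\|\pi^2\|_2$ when $\deg\pi\le 2D$, and $\Gamma=O(n^{c/2})$. By (1), the variable $\tilde{\mathbb E}_G[1]$ has mean 1 and variance at most $(6t/\alpha)B_1=o(1)$.

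We next replace each inequality by squares plus a small error. Let $\bar f_j$ be the mean of $f_j$ over completions. Adjoin $b_j=\bar f_j^{1/2}$ and $w_j=1/\bar f_j$ to the variables, scaled by fixed powers of $n$ to lie in $[-1,1]$. Put $\xi_j=w_jf_j-1$.

The univariate polynomial $1+\xi+\xi^{2k}$ is nonnegative, so it equals $a_1(\xi)^2+a_2(\xi)^2$ for real polynomials $a_1,a_2$. For every $G$ and every outcome of the planted model,
$$f_j=(b_ja_1(\xi_j))^2+(b_ja_2(\xi_j))^2-b_j^2\xi_j^{2k}. \tag{4}$$
Over completions, $\xi_j$ has mean zero, degree at most $K$ and standard deviation at most $n^{-c}$. By hypercontractivity, $b_j^2\xi_j^{2k}$ has planted $L^2$ norm at most $n^{O(1)-2ck}$.

Use Theorem 1 for the enlarged variables with SoS degree $O(k)$, so that $m=n^{O(k)}$. Suppose $G$ has a refutation of weight at most $n^{Kr}$. Substitute (4) into it and apply $\tilde{\mathbb E}_G$. This gives $\tilde{\mathbb E}_G[1]\le Y(G)$, where
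$$Y=n^{O(k)}\|X_-\|_F+n^{O(r)}\sum_j\sum_{\deg v\le2r}\Big(|\tilde{\mathbb E}_G[vg_j]|+|\tilde{\mathbb E}_G[vb_j^2\xi_j^{2k}]|\Big).$$
The polynomials in this sum have coefficients at most $n^{O(k)}$ and degree at most $D/2$ in $G$. Theorem 1 therefore gives
$$\|Y\|_2\le n^{O(r)-2ck}+n^{O(k)-cD/6}=o(1).$$
So a refutation exists with probability $o(1)$, contradicting condition 2. ∎

## 6. Three lower bounds

In this section $\nu$ is uniform on two points and $\rho=1/(8000\ell)$, so $\varepsilon\le\mathrm e^{-2}$. We always have $D\ge2$.

Given equations $g_1,\dots,g_J$, the *defect* of a functional $\Lambda$ is the least $\eta\ge0$ such that

- $\Lambda[uu^\top]\succeq-\eta I$, and
- $|\Lambda[vg_j]|\le\eta$ whenever $v$ is a monomial and $\deg(vg_j)\le2r$.

A refutation of weight $R$ forces $\Lambda[1]\le R\eta$. Our equations have degree at most 1 in $G$ and hold for every completion. So, by Theorem 1 and (1), the functional $\tilde{\mathbb E}_G$ and its defect satisfy
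$$\mathbb E\eta^2\le(J+1)m^2\mathrm e^{-2D}B,\qquad \mathbb E\,\tilde{\mathbb E}_G[1]=1,\qquad \mathbb E\,\tilde{\mathbb E}_G[1]^2\le B_1. \tag{5}$$

We bound $B_v$ by the standard overlap calculation [KWB]. Let $y$ be a random vector, $y'$ an independent copy, and $|v|\le1$. Then
$$\sum_{|U|=j}\Big(\mathbb E\Big[v\prod_{e\in U}y_e\Big]\Big)^2\le\frac{\|\mathbb E[v\,y^{\otimes j}]\|^2}{j!}\le\frac{\mathbb E|\langle y,y'\rangle|^j}{j!}. \tag{6}$$

### Proof of Theorem D

Put $N=\binom nk$, $\ell=\log(\mathrm e+2N)$ and $D=\lceil3\log m\rceil=O(r\log(\mathrm en/r))$. Set
$$t=\tfrac12\rho\,n^{-k/4}(2D)^{1/2-k/4}.$$
Take $x$ uniform in $\{\pm1\}^n$, and let $y_e=\prod_{i\in e}x_i$. Independently for each $e$, set $z_e=y_e$ with probability $t$, and $z_e=*$ otherwise. Then $\mathbb E[\phi_{\pm1}(z_e)\mid x]=\pm ty_e/2$.

Hypercontractivity on the cube gives $\mathbb E|\langle y,y'\rangle|^j\le(jn)^{jk/2}$. By (6),
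$$B_v\le\sum_{j\le2D}\Big(\frac{t^2}{2\rho^2}\Big)^j\frac{(jn)^{jk/2}}{j!}\le\sum_j(\mathrm e/8)^j\le2.$$
So $\mathbb E\eta^2\le1$ by (5).

The functional $\tilde{\mathbb E}_G$ satisfies $x_i^2=1$ exactly. Add $\eta$ times the uniform expectation on the cube, whose multilinear moment matrix is the identity. The result $\Lambda$ is PSD, has the same objective value, and satisfies $\|\Lambda[1]\|_2\le3$.

Let $Y(G)\ge0$ be the SoS value. The planted mean of the objective is $tN$, so
$$tN\le\mathbb E\big[Y\Lambda[1]\big]\le3\|Y\|_2.$$
Changing one sign changes $Y$ by at most 2, so $\operatorname{Var}Y\le N$ by the Efron–Stein inequality. Since $D=O(n)$, we have $t\sqrt N=\Omega(\sqrt n/\log n)$. Chebyshev's inequality now gives $Y\ge tN/4$ with high probability. ∎

### Sparse graphs

Put $p=d/n$. Sample $G(n,p)$ by first drawing a host graph $H\sim G(n,2p)$, and then keeping each host edge with probability $1/2$. We apply Theorem 1 conditionally on $H$. The coordinates are the host edges, and $G_e\in\{0,1\}$ records whether $e$ is kept. Averaging over $H$ weights each set of $j$ vertex pairs by $(2p)^j$.

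### Proof of Theorem B

The equations are $x_i^2=x_i$ and $G_{ij}x_ix_j=0$, and the objective is $\sum_i x_i$. Take $t=0$ and $\ell=1$. For a small absolute constant $\kappa$, put
$$\beta=\kappa/\sqrt d,\qquad \mu=\beta^2n=\kappa^2/p,\qquad D=\lfloor\mu\rfloor.$$
Since $m\le(3\mathrm en/2r)^{2r}$, we may choose $c$ so small that $m\le\mathrm e^{\mu/100}$. In particular, $\mu\to\infty$.

**The planted model.** Let the $x_i$ be independent Bernoulli($\beta$) variables, and put $y_{ij}=x_ix_j$. Set $z_{ij}=0$ if $y_{ij}=1$, and $z_{ij}=*$ otherwise. Then $\phi_0(z_e)=y_e$ and $\phi_1(z_e)=0$.

The overlap is $\binom Z2$, where $Z\sim\mathrm{Bin}(n,\beta^2)$. Using (6) and the binomial moment bound $\mathbb EZ^i\le(\mu+i)^i$, we get
$$\mathbb E_HB_v\le\sum_{j\le2D}\frac{(p/\rho^2)^j(\mu+2j)^{2j}}{j!}\le\mathrm e^{4p\mu^2/\rho^2}+\sum_{j\le2D}\Big(\frac{16\mathrm e\,pj}{\rho^2}\Big)^j\le3\mathrm e^{\mu/100}.$$
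The last step holds because $p\mu=\kappa^2$ is small. Since $J+1\le m$, (5) gives $\|m^4\eta\|_2=o(1)$. Here and below, expectations include $H$.

**An exact solution.** Change $\tilde{\mathbb E}_G$ to zero on every monomial whose support is not independent in $G$. Each value moves by at most $\eta$. The equations now hold exactly, and the moment matrix is at least $-2m\eta I$.

Let $\Lambda_0$ be the sum of the evaluations at all independent sets of size at most $r$. On rows indexed by these sets, its moment matrix is $TT^\top$, where $T$ is their inclusion matrix. By Möbius inversion, $T^{-1}$ has entries in $\{0,\pm1\}$. So $TT^\top\succeq m^{-2}I$.

Adding $2m^3\eta\Lambda_0$ therefore gives a PSD functional satisfying the equations. Its mass is at most $W=\tilde{\mathbb E}_G[1]+2m^4\eta$, so $W\ge0$. Its objective value is at least $\tilde{\mathbb E}_G[\sum_i x_i]$. Writing $Y(G)$ for the SoS value, we conclude that
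$$\beta n\le\mathbb E[YW],\qquad \mathbb EW=1+o(1),\qquad \mathbb EW^2=O(\mathrm e^{\mu/100}).$$

**Concentration.** For each vertex $i$, we have $Y(G-i)\le Y(G)\le Y(G-i)+1$. Vertex exposure and McDiarmid's inequality give
$$\mathbb E\,\mathrm e^{\theta(Y-\mathbb EY)}\le\mathrm e^{\theta^2n/8}\quad\text{for all real }\theta.$$
Put $\bar W=W/\mathbb EW$. The entropy inequality and Jensen's inequality give
$$\beta\,\mathbb E[\bar W(Y-\mathbb EY)]\le\mathbb E[\bar W\log\bar W]+\mu/8\le\log\mathbb E\bar W^2+\mu/8\le\mu/50+\mu/8.$$
Since $\mu/\beta=\beta n$, it follows that $\mathbb EY\ge3\beta n/4$. Hence $Y\ge\beta n/2$, except with probability $\mathrm e^{-\mu/8}$. ∎

### Proof of Theorem C

The equations are
$$x_{ia}^2=x_{ia},\qquad x_{ia}x_{ib}=0\ \ (a\ne b),\qquad \sum_ax_{ia}=1,\qquad G_{ij}x_{ia}x_{ja}=0.$$
We work with $k$ colors and prove the claim for $k+3$, which suffices after enlarging $C$.

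Put $\mu=n/k^2$, $D=\lfloor\mu\rfloor$, $t=2/k$ and $\ell=\log(\mathrm e+8dk^2)$. Except with exponentially small probability, $H$ has at most $2dn$ edges, and then this $\ell$ is admissible. For large $C$, we have $t\le\rho$, and $d/(\rho k)^2$ is below any prescribed absolute constant.

**The planted model.** Let $x$ encode a uniformly random coloring. Set $z_e=0$ on monochromatic host edges. On the other host edges, independently set $z_e=1$ with probability $1/(k-1)$, and $z_e=*$ otherwise. With $y_e=\mathbf 1[e\text{ is monochromatic}]-1/k$, we have
$$\mathbb E[\phi_0(z_e)\mid x]=y_e,\qquad \mathbb E[\phi_1(z_e)\mid x]=-y_e/(k-1).$$

Take two independent colorings, and let $Z_{ab}$ count the vertices colored $(a,b)$. Let $\zeta_i$ be the tensor product of the two centered color vectors of vertex $i$. Then
$$2\langle y,y'\rangle=\Big\|\sum_i\zeta_i\Big\|^2-\sum_i\|\zeta_i\|^2.$$
The vector $\sum_i\zeta_i$ is an orthogonal projection of $(Z_{ab}-\mu)_{a,b}$. So $2|\langle y,y'\rangle|\le n+\sum_{a,b}(Z_{ab}-\mu)^2$. With $\theta=2p/\rho^2$, inequality (6) gives
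$$\mathbb E_HB_v\le\mathrm e^{\theta n}\,\mathbb E\prod_{a,b}\sum_{j\le2D}\frac{\theta^j(Z_{ab}-\mu)^{2j}}{j!}.$$

Replacing the $Z_{ab}$ by independent Poisson($\mu$) variables costs a factor $O(\sqrt n)$, since those sum to $n$ with probability $\Omega(n^{-1/2})$. For such variables, Bernstein's inequality gives $\mathbb E(Z-\mu)^{2j}\le(C_0j\mu)^j$ for $j\le2\mu$, with $C_0$ absolute. As $\theta\mu=2d/(\rho k)^2$ is small, each factor has mean at most 2. Thus $\mathbb E_HB_v=O_{d,k}(\sqrt n)$.

Take $r=\lceil\delta n\rceil$. Choose $\delta$ so small that there are at most $\mathrm e^{D/100}$ monomials of degree at most $2r$ in $(k+3)n$ variables.

Call a graph *good* if it has a functional with $\Lambda[1]\ge1/2$ and defect at most $\mathrm e^{-D/2}$. By (5) and Markov's inequality, $\eta\le\mathrm e^{-D/2}$ except with exponentially small probability. By (5) and Cauchy–Schwarz, $\tilde{\mathbb E}_G[1]\ge1/2$ with probability $\Omega(n^{-1/2})$. So $G$ is good with probability $\Omega(n^{-1/2})$.

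**Boosting the probability.** We use the concentration argument of Shamir–Spencer and Łuczak (see [AS]). By vertex exposure, with high probability $G$ agrees with some good graph outside a set $T$ of at most $\sqrt n\log n$ vertices.

With high probability, no set of $i\le\sqrt n\log n$ vertices spans $3i/2$ or more edges. Indeed, the expected number of such sets is at most
$$\sum_i(\mathrm en/i)^i(\mathrm e\,id/3n)^{3i/2}=o(1).$$
Then $G[T]$ is 2-degenerate, and hence 3-colorable.

Substitute constants that color $T$ properly with three new colors, and set the variables of the new colors to zero outside $T$. This sends each monomial to a monomial or to zero. It sends each equation of $G$ to an equation of the good graph or to zero.

Composing this substitution with the good graph's functional gives a functional for $(k+3)$-coloring $G$. Its mass is at least $1/2$, and its defect is at most $\mathrm e^{D/100}\mathrm e^{-D/2}$. Every degree-$2r$ refutation therefore has weight at least $\mathrm e^{D/3}$. This exceeds $\mathrm e^{\delta n}$ when $\delta$ is small. ∎
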